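\documentclass[11pt]{article}

\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\B}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
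\newcommand{\1}{\mathbf 1}

\title{Symmetrization and Rigidity of Vortices in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $u\in W^{1,2}(\B_1;\R^n)$ satisfy $u=x$ on $\partial\B_1$ and $|u|\le1$.
Let $u^\star$ be the map with direction $x/|x|$ whose modulus is the radially
nondecreasing rearrangement of $|u|$. We prove that, in every dimension
$n\ge2$,
\[
 \int_{\B_1}|Du^\star|^2\le\int_{\B_1}|Du|^2,
\]
with equality only if $u=u^\star$. The same holds for all Schatten
$p$-energies with $p\ge2$. It follows that minimizers are radial vortices for
an essentially arbitrary potential $W(|u|)$, which may be nonconvex,
discontinuous, or infinite. The minimality theorems for the constraint map
vortex and for the Ginzburg--Landau vortex are special cases. The proof rests on
a sharp isoperimetric inequality for unit vector fields, which we obtain from a
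Dirac operator and a prescribed mean curvature problem.
\end{abstract}

\section{Introduction}\label{sec:introduction}

Schwarz symmetrization does not increase the Dirichlet energy of a nonnegative
function, and it preserves the distribution of its values. It therefore reduces
a scalar minimization problem in a ball to one variable, whatever the potential
may be. For a map that carries a topological degree, this argument reaches only
part of the energy. If $u=h\omega$ with $h=|u|$ and $|\omega|=1$, then
\[
 |Du|^2=|\nabla h|^2+h^2|D\omega|^2.
\]
Symmetrization lowers the integral of the first term, but it may raise that of
the second. Indeed, a thin layer on which $h$ is small lets $\omega$ turn at
little cost, and this saving is lost when the layer is collected into a ball.

The basic setting for this question is the unit ball of $\R^n$ with the
boundary condition $u=x$. One asks whether minimizers of
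\begin{equation}\label{eq:model}
 \int_{\B_1}\bigl(|Du|^2+W(|u|)\bigr)\dd x
\end{equation}
have the form $f(|x|)\,x/|x|$. So far this has been decided one potential at a
time. For the constraint $|u|=1$, the minimality of $x/|x|$ is due to
J\"ager--Kaul, Brezis--Coron--Lieb, and Lin \cite{JK,BCL,Lin}. For the
constraint $|u|\ge a$, Figalli, Guerra, Kim, and Shahgholian treated $n\ge7$ by
Hardy's inequality \cite[Proposition~3.1]{FGKS}. Deng, Li, Liu, and Ma
\cite{DLLM} settled $3\le n\le6$ by means of a density bound for tangent maps
and a monotonicity formula in the parameter $a$; their paper is the starting
point of the present one. For the Ginzburg--Landau potential, the question goes
back to \cite[Problem~10]{BBH}. It was answered for $n\ge7$ in \cite{INSZ}, for
$n=2$ by Chen, Liu, Wei, and Yang \cite{CLWY}, and in all dimensions by Ignat
and Nguyen \cite{IN}. The last two proofs use the minimality of the entire
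vortex \cite{Mironescu,MP,Pisante} and fine estimates on the radial profile of
the quartic model.

We show that these results are instances of one rearrangement inequality. For a
matrix $A$ with singular values $s_1,\dots,s_n$, let
$\|A\|_p=(\sum_i s_i^p)^{1/p}$ be its Schatten norm. Set
\[
 E_p(u)=\int_{\B_1}\|Du\|_p^p\dd x,
 \qquad
 \cA_p=\bigl\{u\in W^{1,p}(\B_1;\R^n):\Tr u=x,\ |u|\le1\text{ a.e.}\bigr\}.
\]
Thus $E_2$ is the Dirichlet energy. For $u\in\cA_p$, define
\begin{equation}\label{eq:star}
 u^\star(x)=f(|x|)\frac{x}{|x|},
 \qquad
 f(r)=\inf\bigl\{t\ge0:|\{x\in\B_1:|u(x)|\le t\}|\ge|\B_r|\bigr\}.
\end{equation}
The functions $|u|$ and $|u^\star|$ have the same distribution.

\begin{theorem}\label{thm:main}
Let $n\ge2$, $2\le p<\infty$, and $u\in\cA_p$. Then $u^\star\in\cA_p$ and
\[
 E_p(u^\star)\le E_p(u).
\]
Equality holds if and only if $u=u^\star$ almost everywhere.
\end{theorem}

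The equality statement needs no assumption on the critical set of $|u|$, in
contrast with the scalar case \cite{BZ}. For variational problems we obtain the
following consequence.

\begin{corollary}\label{cor:potential}
Let $n\ge2$ and $2\le p<\infty$. Let $W:[0,\infty)\to[0,\infty]$ be lower
semicontinuous, with $W(t)\ge W(1)$ for $t\ge1$. Suppose that
\[
 \cF(u)=E_p(u)+\int_{\B_1}W(|u|)\dd x
\]
is finite for some $u\in W^{1,p}(\B_1;\R^n)$ with trace $x$. Then $\cF$ attains
its minimum among such maps, and every minimizer has the form $f(|x|)\,x/|x|$
with $f$ nonnegative and nondecreasing. If $t\mapsto W(t^{1/p})$ is convex on
$[0,1]$, the minimizer is unique.
\end{corollary}

For $p=2$, the last assertion applies to the constraint $|u|\ge a$ and to
$W(t)=\eps^{-2}(1-t^2)^2$, and so recovers the main theorems of
\cite{DLLM,CLWY,IN}. The symmetry assertion requires no convexity, continuity,
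or monotonicity of $W$. It covers, for example, the Bernoulli constraint maps of
\cite{FGKSB} with a spherical obstacle, vectorial Alt--Phillips energies, the
potential $\eps^{-2}t^2(1-t^2)^2$, and potentials with any number of wells.
Cylindrical domains and targets of revolution are treated in
Corollary~\ref{cor:cylinder}.

Lieb and Loss \cite{LL} pointed out that the standard scalar methods do not
apply to \eqref{eq:model}. The closest precedent for our approach is the recent
work of Murakami \cite{Murakami} on the magnetic Ginzburg--Landau vortex in the
plane. He rearranges the modulus and controls the remaining energy with the
remainder in the scalar P\'olya--Szeg\H o inequality. We use that remainder for
the same purpose. His argument is two-dimensional, and the main issue here is to
estimate the angular energy when $n\ge3$. This is done by the next theorem, in
which $P$ denotes perimeter.

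\begin{theorem}\label{thm:iso}
Let $n\ge2$, let $Z\subset\R^n$ be compact, and let
$\omega\in C^1(\R^n\setminus Z;\Sph^{n-1})$ agree with $x/|x|$ outside some
ball. Let $K\supset Z$ be a bounded open set of finite perimeter. If
$|\B_s|\ge|K|$, then
\begin{equation}\label{eq:iso}
 P(K)+\sup\Bigl\{\int_{U\setminus K}\|D\omega\|_1\dd x:\
 U\supset K,\ |U|=|\B_s|\Bigr\}\ge P(\B_s).
\end{equation}
\end{theorem}

For $|\B_s|=|K|$ this is the classical isoperimetric inequality. Equality holds
for every $s\ge R$ when $\omega=x/|x|$ and $K=\B_R$. One may view
\eqref{eq:iso} as a sharp form, valid in all dimensions, of the ball growth
estimates of Jerrard and Sandier \cite{Jerrard,Sandier}.

The proof of Theorem~\ref{thm:main} uses neither an Euler equation for $u$ nor
any analysis of its singularities. It has three parts.

\paragraph{The isoperimetric inequality.}
A hypersurface enclosing $Z$ cannot have mean curvature larger than
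$\|D\omega\|_1$ everywhere. For smooth hypersurfaces this is a known principle
of scalar curvature geometry; see \cite{Gromov,Lott,Brendle,WWZ}. We prove a
version for distance functions, using Witten's deformation \cite{Witten} with a
potential that depends on the distance, as in \cite{CZ}. If \eqref{eq:iso}
failed, a minimizer of a prescribed mean curvature functional (a $\mu$-bubble in
the terminology of \cite{Gromov}) would violate this principle. The idea of
passing from a mean curvature bound at one point to an isoperimetric inequality
appears in Kleiner's work \cite{Kleiner}.

\paragraph{Superposition.}
We apply \eqref{eq:iso} to $\omega=u/|u|$, with $K$ the sublevel set of $|u|$ of
volume $|\B_R|$. The pairs $(R,s)$ are chosen as the connected components of the
superlevel sets of
\[
 w(r)=f(r)^pr^{1-p}.
\]
Adding the resulting inequalities shows that symmetrization raises the angular
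energy by at most the integral of the isoperimetric deficits against $p(w')_+$.
It lowers the energy of the modulus by at least their integral against
$p(f')^p$. Young's inequality gives $w'\le(f')^p$ for every profile, which
proves the comparison.

\paragraph{Rigidity.}
If equality holds, suitable truncations of $\omega$ are gradients of convex
functions. This forces $\omega=x/|x|$, after which the modulus is determined by
an elementary rearrangement argument.

\medskip
Section~\ref{sec:preliminaries} collects the facts about the modulus that we
need. Theorem~\ref{thm:iso} is proved in Section~\ref{sec:iso}, and the energy
comparison in Section~\ref{sec:comparison}. Section~\ref{sec:rigidity} treats
the equality case and the applications.

\section{Preliminaries}\label{sec:preliminaries}

We fix $n\ge2$ and $2\le p<\infty$, and write $e_r=x/|x|$ and
$t_+=\max\{t,0\}$. Standard facts on sets of finite perimeter are taken from
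\cite{Maggi}, and the area formula and Alexandrov's theorem from \cite{EG}.

Every $u\in\cA_p$ is extended to $\R^n$ by $u=e_r$ outside $\B_1$. Put $h=|u|$.
On $\{h>0\}$, set
\[
 \omega=\frac uh,\qquad
 D\omega=\frac1h(I-\omega\otimes\omega)Du,\qquad
 \kappa=\frac{\|D\omega\|_1}{n-1},
\]
and let these quantities be zero on $\{h=0\}$. Outside $\B_1$ we have
$\kappa=1/|x|$.

\begin{lemma}\label{lem:pointwise}
Almost everywhere,
\begin{equation}\label{eq:pointwise}
 \|Du\|_p^p\ge|\nabla h|^p+h^p\|D\omega\|_p^p
 \ge|\nabla h|^p+(n-1)h^p\kappa^p.
\end{equation}
For a map $f(|x|)e_r$ with $f\ge0$, all three expressions equal
$|f'|^p+(n-1)f^p/|x|^p$.
\end{lemma}

\begin{proof}
On $\{h=0\}$ all terms vanish almost everywhere. Elsewhere,
$Du=\omega\otimes\nabla h+hD\omega$, and $D\omega$ takes values in
$\omega^\perp$. Complete $\omega$ to an orthonormal basis of eigenvectors of
$D\omega\,D\omega^{\mathsf T}$. In this basis, the diagonal entries of
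$M=Du\,Du^{\mathsf T}$ are $|\nabla h|^2$ and $h^2s_i^2$, where
$s_1,\dots,s_{n-1}$ are the $n-1$ largest singular values of $D\omega$. Since
$p/2\ge1$, Jensen's inequality gives $\tr M^{p/2}\ge\sum_iM_{ii}^{p/2}$. This is
the first inequality, and the second is H\"older's inequality. The singular
values of $D(fe_r)$ are $|f'|$ and, $n-1$ times, $f/|x|$.
\end{proof}

Let $f$ be given by \eqref{eq:star}, and set $f=1$ on $[1,\infty)$. Then
$1-f(|x|)$ is the Schwarz symmetrization of $1-h\in W_0^{1,p}(\B_1)$. By the
scalar P\'olya--Szeg\H o inequality \cite{BZ}, $f$ is locally absolutely
continuous on $(0,\infty)$ and $\int_{\B_1}f'(|x|)^p\dd x<\infty$.

By Ryff's theorem \cite{Ryff}, there is a measurable function
$\rho:\R^n\to(0,\infty)$ such that
\begin{equation}\label{eq:rho}
 h=f(\rho)\ \text{a.e.},\qquad
 |\{\rho<r\}|=|\B_r|\ \text{for all }r>0,\qquad
 \rho=|x|\ \text{outside }\B_1.
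\end{equation}
Write $K_t=\{h<t\}$. For Borel functions $\Phi\ge0$, the coarea formula and the
change of variables formula read
\begin{equation}\label{eq:coarea}
 \int_{\R^n}\Phi(h)|\nabla h|\dd x=\int_0^1\Phi(t)P(K_t)\dd t,
 \qquad
 \int_{f(0+)}^1\Phi(t)\dd t=\int_0^1\Phi(f(R))f'(R)\dd R.
\end{equation}
Let $G\subset(0,1)$ be the set where $f'$ exists and is positive. By the second
identity, a property that holds for almost every $t\in(0,1)$ holds at $t=f(R)$
for almost every $R\in G$. If $R\in G$, then $f$ takes the value $f(R)$ only at
$R$. Hence, up to null sets,
\[
 K_{f(R)}=\{\rho<R\},\qquad\{h>f(R)\}=\{\rho>R\}.
\]
We define the isoperimetric deficit
\[
 \delta(R)=P(K_{f(R)})-P(\B_R)\ge0\quad(R\in G),\qquad\delta(0)=0.
\]

\begin{lemma}\label{lem:modulus}
We have
\begin{equation}\label{eq:modulus}
 \int_{\B_1}|\nabla h|^p\dd x
 \ge\int_{\B_1}f'(|x|)^p\dd x+p\int_Gf'(R)^p\,\delta(R)\dd R.
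\end{equation}
In particular, the last integral is finite.
\end{lemma}

\begin{proof}
Define $b(f(R))=f'(R)$ for $R\in G$, and $b=0$ outside $f(G)$. By
\eqref{eq:rho} and \eqref{eq:coarea},
\[
 \int_{\B_1}b(h)^p\dd x=\int_G(f')^pP(\B_R)\dd R,
 \qquad
 \int_{\B_1}b(h)^{p-1}|\nabla h|\dd x
 =\int_G(f')^p\bigl(P(\B_R)+\delta(R)\bigr)\dd R.
\]
It remains to integrate Young's inequality
$|\nabla h|^p\ge p\,b(h)^{p-1}|\nabla h|-(p-1)b(h)^p$.
\end{proof}

\section{The sharp isoperimetric inequality for unit vector fields}
\label{sec:iso}

In this section $\omega$ and $Z$ are as in Theorem~\ref{thm:iso}, and
\[
 q=\|D\omega\|_1\qquad\text{on }\R^n\setminus Z.
\]

\subsection{A Dirac operator and the mean curvature bound}

Topology enters the proof only through the following lemma.

\begin{lemma}\label{lem:dirac}
Let $\Theta:\R^n\to\R^n$ be Lipschitz, and suppose that $\Theta(x)=\mu x$
outside a ball, for some $\mu>0$. Then there is a nonzero
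$\phi\in W^{1,2}(\R^n)$ with $|x|\phi\in L^2$ such that
\begin{equation}\label{eq:dirac}
 \int_{\R^n}\Bigl(|\nabla\phi|^2
 +\bigl(|\Theta|^2-\|D\Theta\|_1\bigr)\phi^2\Bigr)\dd x\le0.
\end{equation}
\end{lemma}

\begin{proof}
On the exterior algebra $\Lambda=\Lambda^*\R^n$, let
\[
 \gamma(v)=v\wedge{}-\iota_v,\qquad\hat\gamma(v)=v\wedge{}+\iota_v
 \qquad(v\in\R^n).
\]
The first operator is skew and the second is symmetric. Both exchange even and
odd forms, and
\[
 \gamma(v)^2=-|v|^2,\qquad\hat\gamma(v)^2=|v|^2,\qquad
 \gamma(v)\hat\gamma(v')=-\hat\gamma(v')\gamma(v).
\]
Let $\cH=\{\psi\in W^{1,2}(\R^n;\Lambda):|x|\psi\in L^2\}$, and define
\[
 \cD_\Theta=\sum_i\gamma(e_i)\partial_i+\hat\gamma(\Theta):\cH\to L^2.
\]
Integration by parts for smooth compactly supported $\psi$, followed by
approximation in $\cH$, gives
\begin{equation}\label{eq:weitzenbock}
 \int|\cD_\Theta\psi|^2
 =\int\Bigl(|\nabla\psi|^2+|\Theta|^2|\psi|^2
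 +\sum_i\langle\gamma(e_i)\hat\gamma(\partial_i\Theta)\psi,\psi\rangle\Bigr).
\end{equation}
The last sum does not depend on the orthonormal basis $(e_i)$. Evaluating it in
a basis of right singular vectors of $D\Theta$, we see that it is at least
$-\|D\Theta\|_1|\psi|^2$.

For $\Theta_0(x)=\mu x$, the square $\cD_{\Theta_0}^2$ acts on $k$-forms as the
harmonic oscillator
\[
 -\Delta+\mu^2|x|^2+\mu(2k-n).
\]
Thus $\cD_{\Theta_0}$ is self-adjoint with domain $\cH$, has discrete spectrum,
and its kernel is spanned by the $0$-form $e^{-\mu|x|^2/2}$. As a map from even
forms in $\cH$ to odd forms in $L^2$, it is therefore Fredholm of index one.
Since $\Theta-\Theta_0$ is bounded and compactly supported,
$\cD_\Theta-\cD_{\Theta_0}:\cH\to L^2$ is compact by Rellich's theorem. Hence
$\cD_\Theta$ also has index one on even forms, and $\cD_\Theta\psi=0$ for some
$\psi\ne0$. Now take $\phi=|\psi|$ and use $|\nabla\phi|\le|\nabla\psi|$ in
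\eqref{eq:weitzenbock}.
\end{proof}

\begin{proposition}\label{prop:obstruction}
Let $d:\R^n\to[0,\infty)$ be $1$-Lipschitz and let $0<\alpha<\beta$. Suppose
that $\{d\ge\alpha\}$ is bounded, that $Z\subset\{d>\beta\}$, and that
$|\nabla d|=1$ almost everywhere on $\{d>0\}$. Then there is no $\eta>0$ for
which
\begin{equation}\label{eq:superharmonic}
 -\Delta d\ge q+\eta
\end{equation}
holds in distributions on a neighborhood of $\{\alpha\le d\le\beta\}$.
\end{proposition}

\begin{proof}
Suppose that \eqref{eq:superharmonic} holds. Choose $L\ge1$ such that
$\{d\ge\alpha\}\subset\B_L$ and $\omega=e_r$ outside $\B_L$. Put
\[
 \ell=\frac{\beta-\alpha}2,\qquad
 \bar q=\sup_{\{d\le\beta\}}q<\infty,\qquad
 m(x)=\max\Bigl\{1,\frac{|x|}L\Bigr\}.
\]
For $T>0$, define
\[
 \theta(t)=T\min\Bigl\{1,\frac{(\beta-t)_+}\ell\Bigr\},\qquad
 \chi(t)=\min\Bigl\{1,\frac{(\alpha+\ell-t)_+}\ell\Bigr\},\qquad
 \vartheta=\theta-T\chi^2.
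\]
Then $\vartheta$ is nonnegative and vanishes outside $(\alpha,\beta)$. Below,
these functions and their derivatives are evaluated at $d(x)$. The positive
level sets of $d$ are null, since $|\nabla d|=1$ almost everywhere on $\{d>0\}$.

The field $\Theta=m\,\theta\,\omega$, extended by zero to $Z$, is Lipschitz and
equals $(T/L)x$ outside $\B_L$. Let $\phi$ be given by Lemma~\ref{lem:dirac}. We
test \eqref{eq:superharmonic} with $\vartheta\phi^2$, which is justified by
approximating $\phi$ in $W^{1,2}$ by smooth functions. This gives
\[
 \int(q+\eta)\vartheta\phi^2
 \le\int\bigl(\vartheta'\phi^2+2\vartheta\phi\,\nabla d\cdot\nabla\phi\bigr)
 \le\int\bigl((\vartheta'+\vartheta^2)\phi^2+|\nabla\phi|^2\bigr).
\]
Together with \eqref{eq:dirac}, we obtain
\begin{equation}\label{eq:V}
 \int V\phi^2\le0,\qquad
 V=|\Theta|^2-\|D\Theta\|_1+(q+\eta)\vartheta-\vartheta'-\vartheta^2.
\end{equation}

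On $\{d>\beta\}$ we have $V=0$. On $\{d<\alpha\}$,
\[
 V\ge m^2T^2-mT\bar q-T>0\qquad\text{if }T>\bar q+1.
\]
On $\{\alpha<d<\beta\}$ we have $m=1$ and
$\|D\Theta\|_1\le-\theta'+\theta q$, so that
\[
 V\ge\eta\vartheta+(\theta-\vartheta)(\theta+\vartheta-q)+(\theta-\vartheta)'.
\]
Where $\alpha+\ell<d<\beta$, the right side is $\eta\theta>0$. Where
$\alpha<d<\alpha+\ell$, it is at least
\[
 T\Bigl(\eta+(T-\bar q-\eta)\chi^2-\frac{2\chi}\ell\Bigr),
\]
which is positive if $\eta(T-\bar q-\eta)>\ell^{-2}$.

Thus, for large $T$, we have $V>0$ almost everywhere on $\{d\le\beta\}$. By
\eqref{eq:V}, $\phi$ vanishes almost everywhere on this set. Since $\Theta=0$ on
its complement, \eqref{eq:dirac} reduces to $\int|\nabla\phi|^2\le0$. Hence
$\phi=0$, a contradiction.
\end{proof}

\subsection{Prescribed mean curvature and the sharp constant}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Assume that \eqref{eq:iso} fails. We shall construct a function $d$ that
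contradicts Proposition~\ref{prop:obstruction}.

Choose $\eps_0>0$ such that $K$ contains the $2\eps_0$-neighborhood of $Z$. On
the closed $\eps_0$-neighborhood of $\R^n\setminus K$, the function $q$ is
uniformly continuous and tends to zero at infinity. For $0<\eps<\eps_0$, set
\begin{equation}\label{eq:g}
 g(y)=\max_{|x-y|\le\eps}q(x)+\eps e^{-|y|},\qquad y\in\R^n\setminus K.
\end{equation}
This function is continuous, tends to zero at infinity, and converges uniformly
to $q$ as $\eps\downarrow0$. We fix $\eps$ so small that
\begin{equation}\label{eq:failure}
 P(K)+\int_{U\setminus K}g\dd x<P(\B_s)
 \qquad\text{whenever }U\supset K,\ |U|=|\B_s|.
\end{equation}

We first minimize
\[
 J(U)=P(U)-\int_{U\setminus K}g\dd x
\]
among sets $U\supset K$ with $|U|\le|\B_s|$. A minimizing sequence has bounded
perimeters, so a subsequence converges in $L^1_{\loc}$. Both constraints pass to
the limit and the perimeter is lower semicontinuous. The integrals of $g$
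converge because the volumes are bounded and $g$ vanishes at infinity. Hence a
minimizer $U$ exists, and $J(U)\le J(K)=P(K)$. If $|U|=|\B_s|$, then
\eqref{eq:failure} would give $P(U)<P(\B_s)$, against the classical
isoperimetric inequality. Therefore
\begin{equation}\label{eq:slack}
 |U|<|\B_s|.
\end{equation}

Let
\[
 \Omega=\{x:|\B_\tau(x)\setminus U|=0\text{ for some }\tau>0\},
 \qquad
 d=\dist(\,\cdot\,,\R^n\setminus\Omega).
\]
The set $\Omega$ is open, contains $K$, and satisfies $|\Omega\setminus U|=0$.
Since its measure is finite, $\{d\ge\alpha\}$ is bounded for every $\alpha>0$.
Moreover $d\ge2\eps_0$ on $Z$. The function $d$ is locally semiconcave in
$\Omega$. By Alexandrov's theorem, at almost every $x\in\Omega$ it has an
expansion
\begin{equation}\label{eq:taylor}
 d(x+\xi)=d(x)+\nu\cdot\xi+\tfrac12A\xi\cdot\xi+o(|\xi|^2)
\end{equation}
with $A=A(x)$ symmetric. The distribution $-\Delta d$ is a measure in $\Omega$
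with absolutely continuous part $-\tr A$ and nonnegative singular part.

We next claim that, if \eqref{eq:taylor} holds at $x$ and $y\notin\Omega$
satisfies $|x-y|=d(x)$, then
\begin{equation}\label{eq:claim}
 -\tr A\ge g(y).
\end{equation}
Since $d$ is affine with slope one on the segment from $y$ to $x$, we have
$\nu=(x-y)/|x-y|$ and $A\nu\cdot\nu=0$. For $\lambda>0$, put
\[
 \varphi(z)=\nu\cdot(z-y)+\tfrac12(A-\lambda I)(z-y)\cdot(z-y),
 \qquad
 N=-\frac{\nabla\varphi}{|\nabla\varphi|}.
\]
The unit field $N$ is smooth near $y$, and $\dv N(y)=-\tr A+(n-1)\lambda$. If
$z\notin\Omega$, then $d(x+z-y)\le|x-y|=d(x)$. By \eqref{eq:taylor}, for small
$\tau>0$,
\begin{equation}\label{eq:touch}
 \varphi(z)\le-\frac\lambda4|z-y|^2
 \qquad\text{on }\B_\tau(y)\setminus\Omega.
\end{equation}

Suppose that \eqref{eq:claim} fails. We can then choose $\lambda$, and
afterwards $\tau$, so that \eqref{eq:touch} holds, $N$ is smooth on the closure
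of $B=\B_\tau(y)$, and $\dv N<g$ on $B\setminus K$. By \eqref{eq:slack} we may
also require $|B|<|\B_s|-|U|$. Set
\[
 F=\{z\in B:\varphi(z)>-\lambda\tau^2/16\}.
\]
This is a neighborhood of $y\notin\Omega$, so $|F\setminus U|>0$. By
\eqref{eq:touch}, $F\setminus U$ lies in $\B_{\tau/2}(y)$ up to a null set. On
$\partial F\cap B$, the field $N$ is the outer unit normal of $F$.
Submodularity of the perimeter and the divergence theorem therefore give
\[
 P(U\cup F)-P(U)
 \le P(F;B)-P(U\cap F;B)
 \le\int_{F\setminus U}\dv N\dd x
 <\int_{F\setminus U}g\dd x.
\]
Thus $U\cup F$ is a competitor with $J(U\cup F)<J(U)$. This contradiction proves
\eqref{eq:claim}.

If $d(x)<\eps$, then $g(y)\ge q(x)+\eps e^{-|x|-\eps}$ by \eqref{eq:g}. Hence
there is $\eta>0$ such that $-\Delta d\ge q+\eta$ in distributions on the
bounded open set $\{\eps/8<d<\eps\}$. This contradicts
Proposition~\ref{prop:obstruction} with $\alpha=\eps/4$ and $\beta=\eps/2$.
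\end{proof}

\section{From the isoperimetric inequality to the energy comparison}
\label{sec:comparison}

We return to a map $u\in\cA_p$ and to the notation of
Section~\ref{sec:preliminaries}. The weight
\[
 w(r)=f(r)^pr^{1-p}
\]
is locally absolutely continuous on $(0,\infty)$ and tends to zero at infinity.
Its derivative is $w'=pf'(f/r)^{p-1}-(p-1)(f/r)^p$. Using Young's inequality for
the first bound, we obtain
\begin{equation}\label{eq:wprime}
 (w')_+\le(f')^p,\qquad(w')_+\le r^{1-p}(f^p)'
 \qquad\text{a.e.}
\end{equation}

\subsection{Sublevel sets of a Sobolev map}

For $R\in G\cup\{0\}$ and $s>R$, define
\begin{equation}\label{eq:Gamma}
 \Gamma(R,s)=\frac{\delta(R)}{n-1}
 +\int_{\{\rho>R\}}\Bigl(\kappa-\frac1s\Bigr)_+\dd x
 -\int_{\{\rho>R\}}\Bigl(\frac1\rho-\frac1s\Bigr)_+\dd x.
\end{equation}
The last integral is finite. Indeed, by \eqref{eq:rho},
\begin{equation}\label{eq:model-integral}
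 (n-1)\int_{\{\rho>R\}}\Bigl(\frac1\rho-\frac1s\Bigr)_+\dd x
 =P(\B_s)-P(\B_R)-\frac{n-1}s\bigl(|\B_s|-|\B_R|\bigr).
\end{equation}

\begin{proposition}\label{prop:sublevel}
For almost every $R\in G$, we have $\Gamma(R,s)\ge0$ for all $s>R$. If
$\liminf_{r\downarrow0}w(r)>0$, the same holds for $R=0$, and
\begin{equation}\label{eq:small-levels}
 \liminf_{t\downarrow0}\frac1t\int_0^tP(K_\tau)\dd\tau=0.
\end{equation}
\end{proposition}

\begin{proof}
We first show that, for almost every $t\in(0,1)$ and all $s$ with
$|\B_s|>|K_t|$,
\begin{equation}\label{eq:level}
 P(K_t)+(n-1)\int_{\{h\ge t\}}\Bigl(\kappa-\frac1s\Bigr)_+\dd x
 \ge P(\B_s)-\frac{n-1}s\bigl(|\B_s|-|K_t|\bigr).
\end{equation}
By mollification and a cutoff in $\B_2\setminus\B_{3/2}$, there are smooth maps
$u_j$, equal to $e_r$ outside $\B_2$, such that $u_j\to u$ in $W^{1,p}(\B_2)$.
We may assume that $u_j$ and $Du_j$ converge almost everywhere. Define $h_j$,
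$\kappa_j$, and $K_t^j$ from $u_j$. Apply Theorem~\ref{thm:iso} to $u_j/h_j$,
with $Z=\{u_j=0\}$ and $K=K_t^j$, and use $\kappa_j\le(\kappa_j-1/s)_++1/s$.
This proves \eqref{eq:level} for $u_j$ whenever $P(K_t^j)<\infty$ and
$|K_t^j|\le|\B_s|$.

Almost everywhere on $\{h=0\}$ we have $|\nabla h_j|\le|Du_j|\to0$. Hence
$|\nabla h_j|\to|\nabla h|$ almost everywhere and, by Vitali's theorem, in
$L^1$. The coarea formula gives
\[
 \limsup_j\int_0^1P(K_t^j)\dd t\le\int_0^1P(K_t)\dd t.
\]
If $|\{h=t\}|=0$, then $K_t^j\to K_t$ in measure, so
$\liminf_jP(K_t^j)\ge P(K_t)$. By Fatou's lemma, equality holds here for almost
every $t$. Fix such a $t$ with $P(K_t)<\infty$, and pass to a subsequence along
which the perimeters converge. The functions
$\1_{\{h_j\ge t\}}(\kappa_j-1/s)_+$ converge almost everywhere, are bounded by
$C|Du_j|/t$, and do not depend on $j$ outside $\B_2$. Their integrals therefore
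converge, and \eqref{eq:level} follows.

For $t=f(R)$ with $R\in G$, identity \eqref{eq:model-integral} turns
\eqref{eq:level} into $\Gamma(R,s)\ge0$. This proves the first assertion.

Now suppose that $\liminf_{r\downarrow0}w(r)>0$. Then $f>0$ on $(0,\infty)$, so
$|K_t|\to0$ as $t\downarrow0$. If $f(0+)>0$, the set $K_t$ is null for small $t$
and \eqref{eq:small-levels} is trivial. If $f(0+)=0$, take $t=f(r)$ with $r$
small. Then $t\ge C^{-1}r^{1-1/p}$ and $|K_t|\le|\B_r|$, whence
\[
 \frac1t\int_0^tP(K_\tau)\dd\tau
 =\frac1t\int_{K_t}|\nabla h|\dd x
 \le C\|\nabla h\|_{L^p}\,r^{(n-1)(1-1/p)}\longrightarrow0.
\]
This proves \eqref{eq:small-levels}. Consequently there are levels $t_k\to0$ at
which \eqref{eq:level} holds and $P(K_{t_k})\to0$. Letting $k\to\infty$ gives
$\Gamma(0,s)\ge0$.
\end{proof}

\subsection{Superposition and the global inequality}

For $c>0$, decompose the bounded open set $\{w>c\}\subset(0,\infty)$ into its
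connected components:
\[
 \{w>c\}=\bigcup_i\bigl(R_i(c),s_i(c)\bigr).
\]
A locally absolutely continuous function maps null sets to null sets, and it
maps the zero set of its derivative to a null set. Hence, for almost every $c$,
the positive left endpoints $R_i(c)$ are exactly the points where $w=c$ and
$w'>0$. Such points belong to $G$. After discarding a further null set of values
of $c$, they avoid any prescribed null subset of $G$. If some $R_i(c)$ is zero,
then $\liminf_{r\downarrow0}w\ge c$. Proposition~\ref{prop:sublevel} thus gives
\begin{equation}\label{eq:Gamma-positive}
 \Gamma(R_i(c),s_i(c))\ge0\qquad\text{for a.e. }c>0\text{ and all }i.
\end{equation}
Moreover, the area formula gives, for Borel functions $\Phi\ge0$,
\begin{equation}\label{eq:area}
 \int_0^\infty\sum_{i:R_i(c)>0}\Phi(R_i(c))\dd c=\int_G\Phi\,(w')_+\dd R.
\end{equation}

\begin{proposition}\label{prop:comparison}
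The map $u^\star$ belongs to $\cA_p$, and
\begin{equation}\label{eq:comparison}
 E_p(u)\ge E_p(u^\star)+p(n-1)\,\overline\Gamma,
 \qquad
 \overline\Gamma=\int_0^\infty\sum_i\Gamma(R_i(c),s_i(c))\dd c\ge0.
\end{equation}
\end{proposition}

\begin{proof}
For $r,\sigma>0$, put
\[
 M(r,\sigma)=\int_0^\infty\#\{i:R_i(c)<r,\ s_i(c)>\sigma\}\dd c.
\]
We first prove that
\begin{equation}\label{eq:M}
 M(r,\sigma)\ge f(r)^p\sigma^{1-p}\quad\text{if }\sigma>r,
 \qquad
 M(r,\sigma)\le f(r)^p\sigma^{1-p}\quad\text{if }\sigma<r.
\end{equation}
Let $\sigma>r$. Since $f$ is nondecreasing, $w\ge f(r)^p\sigma^{1-p}$ on
$[r,\sigma]$. For every smaller $c$, one component of $\{w>c\}$ therefore
contains $[r,\sigma]$. This is the first bound. Now let $\sigma<r$. A component
with $R_i<r$ and $s_i>\sigma$ either contains $\sigma$ or has
$R_i\in[\sigma,r)$. By \eqref{eq:area} and \eqref{eq:wprime},
\[
 M(r,\sigma)\le w(\sigma)+\int_\sigma^r(w')_+\dd R
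 \le\sigma^{1-p}f(\sigma)^p+\sigma^{1-p}\bigl(f(r)^p-f(\sigma)^p\bigr),
\]
which is the second bound.

We next rewrite \eqref{eq:Gamma} by means of
\[
 \Bigl(\kappa-\frac1s\Bigr)_+-\Bigl(\frac1\rho-\frac1s\Bigr)_+
 =\int_{1/\rho}^\kappa\1_{\{s>1/\tau\}}\dd\tau.
\]
Separating the two signs of $\kappa-1/\rho$, we find
\begin{align*}
 &\Gamma(R,s)+\int_{\{\kappa<1/\rho\}}\int_\kappa^{1/\rho}
 \1_{\{R<\rho,\ s>1/\tau\}}\dd\tau\dd x\\
 &\qquad=\frac{\delta(R)}{n-1}+\int_{\{\kappa>1/\rho\}}\int_{1/\rho}^\kappa
 \1_{\{R<\rho,\ s>1/\tau\}}\dd\tau\dd x.
\end{align*}
Take $(R,s)=(R_i(c),s_i(c))$, sum over $i$, and integrate in $c$. All terms are
nonnegative by \eqref{eq:Gamma-positive}, so Tonelli's theorem and
\eqref{eq:area} give
\begin{align*}
 &\overline\Gamma+\int_{\{\kappa<1/\rho\}}\int_\kappa^{1/\rho}
 M(\rho,1/\tau)\dd\tau\dd x\\
 &\qquad=\frac1{n-1}\int_G\delta\,(w')_+\dd R
 +\int_{\{\kappa>1/\rho\}}\int_{1/\rho}^\kappa M(\rho,1/\tau)\dd\tau\dd x.
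\end{align*}
By \eqref{eq:M}, $M(\rho,1/\tau)$ is at least $h^p\tau^{p-1}$ on the left and at
most $h^p\tau^{p-1}$ on the right. Also $\kappa=1/\rho$ outside $\B_1$. With
\eqref{eq:wprime}, we conclude that
\[
 p\,\overline\Gamma+\int_{\B_1}h^p(\rho^{-p}-\kappa^p)_+\dd x
 \le\frac p{n-1}\int_G(f')^p\delta\dd R
 +\int_{\B_1}h^p(\kappa^p-\rho^{-p})_+\dd x.
\]
Add $\int_{\B_1}h^p\min\{\kappa,1/\rho\}^p\dd x$ to both sides and use
\eqref{eq:rho}. The result is the angular estimate
\begin{equation}\label{eq:angular}
 p\,\overline\Gamma+\int_{\B_1}\frac{f(|x|)^p}{|x|^p}\dd x
 \le\frac p{n-1}\int_G(f')^p\delta\dd R+\int_{\B_1}h^p\kappa^p\dd x.
\end{equation}
Its right side is finite by Lemmas~\ref{lem:pointwise} and~\ref{lem:modulus}.
When \eqref{eq:angular} is multiplied by $n-1$ and combined with
\eqref{eq:modulus}, the terms containing $\delta$ cancel. By
\eqref{eq:pointwise},
\[
 p(n-1)\,\overline\Gamma
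 +\int_{\B_1}\Bigl(f'(|x|)^p+(n-1)\frac{f(|x|)^p}{|x|^p}\Bigr)\dd x\le E_p(u).
\]
Thus $u^\star$ is a bounded map in $W^{1,p}(\B_1\setminus\{0\};\R^n)$ with trace
$x$ on $\partial\B_1$. Since $n\ge2$, the origin is removable. Hence
$u^\star\in\cA_p$, and the last integral is $E_p(u^\star)$.
\end{proof}

\begin{remark}[The choice of norm]
The Schatten norm cannot in general be replaced by the Frobenius norm when
$p\ne2$. Let $n\ge4$ and $p>3$. Take a smooth path $(\Psi_r)_{0\le r\le1}$ of
M\"obius maps of $\Sph^{n-1}$ that equals the identity near $r=0$ and $r=1$, and
equals a fixed nonisometric map $\Psi$ near $r=1/2$. Let $f(r)=r$ on $[0,1/2]$,
let $f$ rise linearly to $1$ on $[1/2,1/2+\eps]$, and let $f=1$ afterwards. For
$u=f(|x|)\Psi_{|x|}(e_r)$ we have $u^\star=fe_r$. Expanding the integrand on the
thin shell gives
\[
 \int_{\B_1}\bigl(|Du|^p-|Du^\star|^p\bigr)\dd x
 =\eps^{3-p}\Bigl(C\int_{\Sph^{n-1}}\bigl(|D\Psi|^2-(n-1)\bigr)\dd S+o(1)\Bigr)
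\]
with $C>0$. The integral on the right is negative, by H\"older's inequality and
the conformal invariance of $\int|D\Psi|^{n-1}\dd S$.
\end{remark}

\section{Rigidity and uniqueness}\label{sec:rigidity}

\begin{proposition}\label{prop:direction}
If $u\in\cA_p$ and $E_p(u)=E_p(u^\star)$, then $\omega=e_r$ almost everywhere on
$\{h>0\}$.
\end{proposition}

\begin{proof}
By \eqref{eq:comparison}, all the quantities in \eqref{eq:Gamma-positive} vanish
for almost every $c$. Take such a $c<1$. Since $w(1)=1$, one component $(R,s)$
of $\{w>c\}$ contains $1$. Put $t=f(R)$ if $R>0$, and $t=0$ if $R=0$. In both
cases $t<1$ and $\{h>t\}=\{\rho>R\}$ up to a null set. The two integrands in
\eqref{eq:Gamma} agree outside $\B_1$, and $1/\rho>1/s$ inside. Hence
$\Gamma(R,s)=0$ implies
\[
 \delta(R)+(n-1)\int_{\{R<\rho<1\}}\kappa\dd x
 \le(n-1)\int_{\{R<\rho<1\}}\frac{\dd x}\rho=P(\B_1)-P(\B_R),
\]
that is,
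\begin{equation}\label{eq:tight}
 P(K_t)+\int_{\B_1\cap\{h>t\}}\|D\omega\|_1\dd x\le P(\B_1).
\end{equation}

If $R>0$, we may assume that $t$ is a Lebesgue point of $\tau\mapsto P(K_\tau)$,
by discarding a null set of values of $c$. If $R=0$, we have
\eqref{eq:small-levels}. In either case there are $\eps_k\downarrow0$, with
$t+\eps_k<1$, such that
\[
 \frac1{\eps_k}\int_t^{t+\eps_k}P(K_\tau)\dd\tau\longrightarrow P(K_t).
\]
The maps
\[
 v_k=\min\Bigl\{1,\frac{(h-t)_+}{\eps_k}\Bigr\}\,\omega
\]
are Lipschitz functions of $u$. They belong to $W^{1,p}_{\loc}(\R^n;\R^n)$,
equal $e_r$ outside $\B_1$, and converge in $L^1_{\loc}$ to
$v=\1_{\{h>t\}}\omega$. The chain rule, \eqref{eq:coarea}, and \eqref{eq:tight}
give
\[
 \int_{\B_1}\|Dv_k\|_1\dd x\le P(\B_1)+o(1)=\int_{\B_1}\dv v_k\dd x+o(1).
\]
The nonnegative functions $\|Dv_k\|_1-\tr Dv_k$ vanish outside $\B_1$, so they
tend to zero in $L^1(\R^n)$.

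For $Q\in O(n)$ we have $\tr(QDv_k)\le\|Dv_k\|_1$. In the limit,
\[
 \tr\bigl((I-Q)Dv\bigr)\ge0\qquad\text{in distributions on }\R^n.
\]
Taking $Q=e^{\pm\tau S}$ with $S$ skew, dividing by $\tau$, and letting
$\tau\downarrow0$ shows that $Dv$ is symmetric. Taking $Q=I-2\xi\otimes\xi$ with
$|\xi|=1$ shows that it is positive semidefinite. Therefore $v=\nabla\psi$ for a
convex $1$-Lipschitz function $\psi$, which we normalize so that $\psi=|x|$
outside $\B_1$. Its supporting planes at exterior points give $\psi\ge|x|$
everywhere.

Let $x\ne0$ be a point where $\psi$ is differentiable and $e=\nabla\psi(x)$ has
length one. Convexity and the Lipschitz bound give
$\psi(x+\tau e)=\psi(x)+\tau$ for $\tau\ge0$. For all large $\tau$, this reads
$|x+\tau e|=\psi(x)+\tau$. Squaring and comparing coefficients, we get
$x\cdot e=\psi(x)=|x|$, so that $e=e_r$. Thus $\omega=e_r$ almost everywhere on
$\{\rho>R\}$.

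Finally, if $0<r<1$ and $f(r)>0$, then $w\ge f(r)^p$ on $[r,1]$. Hence $R<r$ as
soon as $c<f(r)^p$. As $c\downarrow0$, the sets $\{\rho>R\}$ therefore exhaust
$\{h>0\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The inequality is contained in Proposition~\ref{prop:comparison}. Suppose that
equality holds. By Proposition~\ref{prop:direction}, $u=he_r$, and hence
$\kappa=1/|x|$ almost everywhere on $\{h>0\}$. From \eqref{eq:pointwise},
\eqref{eq:modulus}, and $E_p(u)=E_p(u^\star)$ we obtain
\[
 \int_{\B_1}\frac{h^p}{|x|^p}\dd x
 \le\int_{\B_1}\frac{f(|x|)^p}{|x|^p}\dd x<\infty.
\]
The left side equals
\[
 \int_0^1pt^{p-1}\int_{\B_1\cap\{h>t\}}|x|^{-p}\dd x\dd t,
\]
and the right side has the same form. Since $|x|^{-p}$ is strictly decreasing in
$|x|$, the outer annulus is the only minimizer of the inner integral among
subsets of $\B_1$ of given measure. Therefore $\{h>t\}=\{f(|x|)>t\}$ up to a
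null set, for almost every $t$. This gives $h=f(|x|)$, and so $u=u^\star$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:potential}]
Since $\|\cdot\|_p$ is a norm, a minimizer exists by the direct method and
Fatou's lemma. Let $u$ be any minimizer and put $\tilde u=u/\max\{1,h\}$. The
proof of Lemma~\ref{lem:pointwise} does not use the bound $h\le1$. Together with
the hypothesis on $W$, it gives
\[
 \cF(u)\ge\cF(\tilde u)+\int_{\{h>1\}}|\nabla h|^p\dd x.
\]
Hence $(h-1)_+\in W_0^{1,p}(\B_1)$ has zero gradient, and $u\in\cA_p$. The maps
$u$ and $u^\star$ have the same potential energy, so minimality and
Theorem~\ref{thm:main} give $u=u^\star$.

Now assume that $W(t^{1/p})$ is convex on $[0,1]$, and let $f_0e_r$ and $f_1e_r$
be minimizers. Define $\bar f\ge0$ by $\bar f^p=(f_0^p+f_1^p)/2$. H\"older's
inequality gives
\[
 |\bar f'|^p\le\tfrac12\bigl(|f_0'|^p+|f_1'|^p\bigr).
\]
Where $\bar f>0$, equality requires $(f_0',f_1')$ to be parallel to $(f_0,f_1)$.
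The angular energy is linear in the $p$th power of the profile, and the
potential energy is convex in it. Comparison with $\bar fe_r$ therefore forces
equality almost everywhere. It follows that $(f_0,f_1)$ has constant direction
on the interval $\{\bar f>0\}$. Since $f_0(1)=f_1(1)=1$, we conclude that
$f_0=f_1$.
\end{proof}

We end with an application in which both the domain and the target have
additional dimensions. The choice $\zeta=0$ below gives vortex sheets in
cylinders, and $\zeta(t)=b\sqrt{1-t^2}$ gives maps into spheres and ellipsoids.

\begin{corollary}\label{cor:cylinder}
Let $\Sigma\subset\R^k$ be a bounded open set or a point, and let
$W:\Sigma\times[0,1]\to[0,\infty]$ be Borel. Let $\zeta:[0,1]\to[0,\infty)$ be
continuous and nonincreasing, with $\zeta(1)=0$. Suppose that $(u,z)$ has finite
energy and minimizes
\[
 \int_{\B_1\times\Sigma}\bigl(|Du|^2+|Dz|^2+W(y,|u|)\bigr)\dd x\dd y
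\]
among maps in $W^{1,2}(\B_1\times\Sigma;\R^n\times\R^m)$ that satisfy $|u|\le1$,
$|z|=\zeta(|u|)$, and $(u,z)=(x,0)$ on $\partial\B_1\times\Sigma$. Then
$u(x,y)=f(|x|,y)\,x/|x|$, with $f$ nondecreasing in its first variable.
\end{corollary}

\begin{proof}
Form $u^\star=f(|x|,y)e_r$ on almost every slice $\B_1\times\{y\}$. Put
$z^\star=\zeta(f)e$ for a fixed unit vector $e\in\R^m$. On each slice,
$\zeta(f)$ is the Schwarz symmetrization of $|z|$, so
$\int|D_xz^\star|^2\le\int|D_xz|^2$. Rearrangement is a contraction in $L^2$.
Applied to difference quotients in $y$, this gives
\[
 \int|D_yu^\star|^2\le\int\bigl|\nabla_y|u|\bigr|^2\le\int|D_yu|^2,
 \qquad
 \int|D_yz^\star|^2\le\int|D_yz|^2.
\]
By Theorem~\ref{thm:main}, $\int_{\B_1}|D_xu^\star|^2\le\int_{\B_1}|D_xu|^2$ on
almost every slice. Thus $(u^\star,z^\star)$ is admissible, and it has the same
potential energy as $(u,z)$. Minimality forces equality on almost every slice,
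and Theorem~\ref{thm:main} gives $u=u^\star$.
\end{proof}

\end{document}
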